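\documentclass[titlepage,12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PS}{\mathcal{PS}}
\newcommand{\jB}{\langle B\rangle}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Derivative loss and uniqueness for wave equations without space regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study strictly hyperbolic wave equations whose coefficients are less than Lipschitz continuous in time and merely measurable in space. More generally, we study abstract wave equations whose coefficient is an operator that does not commute with the elastic operator.

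We show that time regularity alone governs these equations. The Zygmund condition gives well-posedness in $H^{1/2}\times H^{-1/2}$ with no derivative loss. The log-Lipschitz condition gives local well-posedness with a finite derivative loss. Results of this kind were known only for coefficients that are at least log-Lipschitz continuous in the space variables. Ours apply to mixed problems in arbitrary open sets, to elasticity, and to Maxwell's equations.

We also find the exact threshold for uniqueness. A modulus of continuity in time guarantees uniqueness of finite energy solutions if and only if it satisfies Osgood's condition. For every other modulus we construct a wave equation, with no lower order terms, that has a nonzero smooth solution with zero Cauchy data.

\vspace{4ex}
\noindent{\bf Mathematics Subject Classification 2020:} 35L90 (35L20, 35A02, 35B65, 35R05).
\end{abstract}

\section{Introduction}

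This paper concerns the wave equation
\begin{equation}
(\rho(t,x)u_{t})_{t}-\dv(a(t,x)\nabla u)=0
\label{eqn:wave}
\end{equation}
with coefficients that are only bounded and measurable with respect to $x$, and its abstract counterpart
\begin{equation}
u''(t)+A^{1/2}c(t)A^{1/2}u(t)=0.
\label{eqn:abstract}
\end{equation}
Here $A$ is a nonnegative self-adjoint operator in a Hilbert space, and $c(t)$ is a bounded symmetric \emph{operator} with $0<\mu_{1}\leq c(t)\leq\mu_{2}$. No relation between $c(t)$ and $A$ is assumed. Every equation generated by a family of symmetric coercive forms with a fixed domain, as in the theory of J.-L.~Lions~\cite{LM}, can be written in this way.

The problem is to decide how much time regularity is needed for existence and for uniqueness. If $c(t)$ is of class $C^{1}$, or has bounded variation, then (\ref{eqn:abstract}) is well-posed in the energy space (see~\cite{LM,Kato,DT}). Below this level the known results require additional structure, as we now recall.

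\paragraph{\textmd{\textit{Scalar coefficients}}}

If $c(t)$ is a number, the spectral theorem turns (\ref{eqn:abstract}) into a family of ordinary differential equations. Uniqueness is then automatic, and the issue is the derivative loss. F.~Colombini, E.~De~Giorgi and S.~Spagnolo~\cite{DGCS} proved that the loss is finite if $c$ is log-Lipschitz continuous. For weaker moduli of continuity it can be infinite (see~\cite{DGCS,CL,GG}). S.~Tarama~\cite{Tarama} proved that the Zygmund condition excludes any loss.

M.~Ghisi and M.~Gobbino~\cite{GG} considered coefficients that have a modulus of continuity $\omega$ and satisfy $|c'(t)|\leq\theta(t)$, with $\theta$ nonincreasing. They showed that the optimal derivative loss is determined by comparing $\log\lambda$ with a quantity that can be written as
\begin{equation}
m(\lambda)=\lambda\int_{0}^{T}g\left(t,\frac{1}{\lambda}\right)dt,
\qquad\text{where}\qquad
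g(t,\sigma):=\min\{\omega(\sigma),\theta(t)\sigma\}.
\label{defn:m-g}
\end{equation}
The present state of the scalar theory is described in~\cite{GG50}.

\paragraph{\textmd{\textit{Coefficients that depend on the space variables}}}

For equations in $\re^{n}$, F.~Colombini and N.~Lerner~\cite{CL} obtained a finite loss, locally in time, for coefficients that are log-Lipschitz continuous in $(t,x)$. F.~Colombini and G.~M\'etivier~\cite{CM} developed the local theory in the same class. F.~Colombini, D.~Del~Santo, F.~Fanelli and G.~M\'etivier proved in~\cite{CDFM1} that there is no loss in $H^{1/2}\times H^{-1/2}$ if the Zygmund condition holds in $(t,x)$. In~\cite{CDFM2} they treated coefficients that are log-Zygmund in $t$ and log-Lipschitz in $x$. These works rely on Littlewood--Paley or paradifferential calculus in the space variables, and use the regularity in $x$ in order to estimate commutators.

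\paragraph{\textmd{\textit{Uniqueness}}}

Uniqueness holds for log-Lipschitz coefficients by~\cite{CL,CM}. It can fail for H\"older continuous coefficients, as shown by F.~Colombini, E.~Jannelli and S.~Spagnolo~\cite{CJS} for an equation with a term of order zero (see also~\cite{CD}). For elliptic and for backward parabolic equations the threshold is Osgood's condition
\begin{equation}
\int_{0}^{1}\frac{d\sigma}{\omega(\sigma)}=+\infty
\label{hp:osgood}
\end{equation}
(see~\cite{TaramaE,DP}). To the best of our knowledge the hyperbolic threshold had not been identified, even for coefficients that are smooth in $x$.

\paragraph{\textmd{\textit{Time regularity alone}}}

We prove that no space regularity, and no commutation, is needed. Table~\ref{table:main} collects the main consequences for (\ref{eqn:wave}) and (\ref{eqn:abstract}). The first column refers only to the time variable, with the coefficients measured in $L^{\infty}$ or in the operator norm.

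\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|l|}
\hline
Zygmund condition & no derivative loss in $H^{1/2}\times H^{-1/2}$\\
\hline
$\omega(\sigma)\ll\sigma|\log\sigma|$ & arbitrarily small derivative loss\\
\hline
$\omega(\sigma)\sim\sigma|\log\sigma|$ & finite derivative loss, locally in time\\
\hline
$\omega$ satisfies (\ref{hp:osgood}) & uniqueness of finite energy solutions\\
\hline
$\omega$ does not satisfy (\ref{hp:osgood}) & uniqueness can fail for smooth solutions\\
\hline
\end{tabular}
\caption{Time regularity vs well-posedness, with no space regularity}
\label{table:main}
\end{table}

The last four rows are special cases of results for the operator version of the classes of~\cite{GG}. The loss is still bounded by a multiple of $\limsup m(\lambda)/\log\lambda$, provided that this number is small. Uniqueness depends on the same function $g$, but in a different way. Up to the value of the constant $\kappa$, it is equivalent to uniqueness for the scalar problem
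\begin{equation}
\sigma'(t)=\kappa\,g(t,\sigma(t)),\qquad\sigma(0)=0.
\label{eqn:ODE}
\end{equation}

\paragraph{\textmd{\textit{Overview of the technique -- Energy estimates}}}

We localize solutions with respect to the \emph{time} frequency. Time averages commute with every space operator, and their commutator with the coefficient involves only its time regularity. For each dyadic average we consider an approximate energy as in~\cite{DGCS}, and we estimate the commutator in the spirit of~\cite{CET}. The outcome is a triangular system of integral inequalities, in which each frequency is fed only by the higher ones. Its solutions grow at most as $\exp(Km(\lambda))$. Space regularity is recovered from the equation at the very end.

The Zygmund case needs a cancellation, which comes from an exact identity for the increments of the primitive of the solution. When this identity is integrated with the weight of $H^{1/2}$, the coefficient survives only through the error of the trapezoidal rule, which is a second order difference.

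For uniqueness we combine Ladyzhenskaya's classical device of integrating the equation in time with a regularization of the coefficient at a variable scale. As in Yudovich's argument for the Euler equations, the scale is tied to the size of the solution. This leads to (\ref{eqn:ODE}).

\paragraph{\textmd{\textit{Overview of the technique -- Counterexamples}}}

The solution with zero data descends from infinite frequency. Each mode is amplified by parametric resonance, as in~\cite{DGCS}, then it generates a lower mode, and finally it is damped and removed. As in~\cite{GG}, the strength of the resonance is chosen period by period. The scheme of modes that oscillate in alternating directions comes from the elliptic examples of A.~Pli\'s~\cite{Plis} and K.~Miller~\cite{Miller}. The descent takes a finite time when (\ref{eqn:ODE}) has a nonzero solution with $\kappa$ small enough.

\paragraph{\textmd{\textit{Related problems and future perspectives}}}

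Unlike~\cite{CL,CM}, we do not consider lower order terms. Our counterexample is two-dimensional and has a matrix coefficient, and we do not know whether there is one for $u_{tt}=(au_{x})_{x}$ with the same regularity. The best constant $\kappa$, which matters when $\theta(t)\sim1/t$, also remains to be found.

\paragraph{\textmd{\textit{Structure of the paper}}}

Section~\ref{sec:statements} contains the statements. Sections~\ref{sec:loss}, \ref{sec:zygmund} and~\ref{sec:uniqueness} deal with the finite derivative loss, the Zygmund case, and uniqueness, respectively. The counterexamples are built in Section~\ref{sec:counter}, and the corollaries are proved in Section~\ref{sec:cor}.

\section{Statements}\label{sec:statements}

\subsection{Notations and main results}

Let $\HH$ be a real Hilbert space, and let $B$ be a skew-adjoint operator in $\HH$. We set $\jB:=(I+B^{*}B)^{1/2}$, and for $\beta\in[0,1]$ we call $\HH_{-\beta}$ the completion of $\HH$ with respect to $\|U\|_{-\beta}:=\|\jB^{-\beta}U\|$. The operator $B$ extends to a contraction from $\HH$ to $\HH_{-1}$, and
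\begin{equation}
Q\in\HH\ \text{ and }\ BQ\in\HH\quad\Longrightarrow\quad Q\in D(B)\ \text{ and }\ (BQ,Q)=0.
\label{eqn:skew}
\end{equation}

We state our results for the first order problem
\begin{equation}
U'(t)=BM(t)U(t),\qquad U(0)=U_{0}.
\label{eqn:U}
\end{equation}
Equation (\ref{eqn:abstract}) corresponds to
\[
U=\begin{pmatrix}A^{1/2}u\\ u'\end{pmatrix},\qquad
B=\begin{pmatrix}0&A^{1/2}\\ -A^{1/2}&0\end{pmatrix},\qquad
M(t)=\begin{pmatrix}c(t)&0\\ 0&I\end{pmatrix}.
\]
If $A$ is coercive, then $U\in\HH_{-\beta}$ means that $(u,u')\in D(A^{(1-\beta)/2})\times D(A^{-\beta/2})$.

\begin{defn}[Coefficients]
A \emph{coefficient} is a norm continuous function $M:[0,T]\to\LL(\HH)$ whose values are symmetric and satisfy $0<\mu_{1}\leq M(t)\leq\mu_{2}$. We always extend it by $M(0)$ for $t<0$ and by $M(T)$ for $t>T$. For $t\geq0$ and $\lambda>0$ we set
\[
r(t,\lambda):=\sup_{h>0}\frac{\|M(t+h)-M(t)\|}{\max\{h,1/\lambda\}},
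\]
and then
\[
m_{M}(\lambda):=\int_{0}^{T}r(t,\lambda)\,dt,
\qquad
\ell(M):=\limsup_{\lambda\to+\infty}\frac{m_{M}(\lambda)}{\log\lambda}.
\]
\end{defn}

\begin{defn}[Classes of coefficients]
A \emph{modulus of continuity} is a function $\omega:[0,+\infty)\to[0,+\infty)$, continuous and vanishing only at $0$, such that $\omega(\sigma)$ and $\sigma/\omega(\sigma)$ are nondecreasing. Let $\theta:(0,T]\to(0,+\infty)$ be continuous and nonincreasing, and let $g$ and $m$ be given by (\ref{defn:m-g}). We also allow $\theta\equiv+\infty$, in which case $g(t,\sigma)=\omega(\sigma)$. A coefficient belongs to $\PS(\omega,\theta)$ if
\[
\|M(t)-M(s)\|\leq g(s,t-s)\qquad\text{whenever }0<s<t\leq T.
\]
\end{defn}

The function $g$ is nondecreasing in $\sigma$, while $g/\sigma$ is nonincreasing. Therefore $m_{M}\leq m$ for every $M\in\PS(\omega,\theta)$.

Since $M(t)$ does not act on $\HH_{-\beta}$, the product $MU$ has no meaning at a fixed time once derivatives have been lost. We define it through its primitive. If $W$ is continuous with values in $\HH$, and $G$ is continuous and piecewise $C^{1}$ with values in $\LL(\HH)$, we write
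\[
\int_{a}^{b}G\,dW:=G(b)W(b)-G(a)W(a)-\int_{a}^{b}G'W\,d\tau.
\]
For every integer $k\geq0$ we set $M_{k}(t):=2^{k}\int_{t}^{t+2^{-k}}M(\tau)\,d\tau$.

\begin{defn}[Solutions]\label{defn:sol}
Let $U\in C^{0}([0,T];\HH_{-1})$, and let $W(t):=\int_{0}^{t}U(\tau)\,d\tau$.
\begin{itemize}
\item $U$ is a \emph{finite energy solution} to (\ref{eqn:U}) if $U\in L^{\infty}((0,T);\HH)$ and $U=U_{0}+BZ$, where $Z(t):=\int_{0}^{t}MU\,d\tau$.
\item Assume that $\ell(M)<+\infty$. Then $U$ is a \emph{weak solution of order} $\beta\in[0,1)$ if $W\in C^{0,1-\beta}([0,T];\HH)$ and $U=U_{0}+BZ$, where
\begin{equation}
Z(t):=\lim_{k\to+\infty}\int_{0}^{t}M_{k}\,dW.
\label{defn:Z}
\end{equation}
A \emph{weak solution} is a weak solution of some order.
\end{itemize}
\end{defn}

The limit exists in $\HH$ by Lemma~\ref{lemma:Z} below. It equals $\int_{0}^{t}MU\,d\tau$ if $U$ is bounded in $\HH$. It equals the Riemann--Stieltjes integral $\int_{0}^{t}M\,dW$ of L.~C.~Young~\cite{Young} if $M$ is H\"older continuous with exponent greater than $\beta$.

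\begin{thm}[Finite derivative loss]\label{thm:loss}
For every $\gamma\in(0,1)$ there exists a constant $K$, depending only on $\gamma$, $\mu_{1}$, $\mu_{2}$, with the following property. Let $M$ be a coefficient with $\ell(M)<+\infty$, and let $\delta:=K\ell(M)$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item \emph{(Existence).} Let $\alpha\geq0$ satisfy $\alpha+\delta<\gamma$, and let $U_{0}\in\HH_{-\alpha}$. Then there exists a function $U$ that, for every $\beta\in(\alpha+\delta,1)$, is a weak solution of order $\beta$ to (\ref{eqn:U}), belongs to $C^{0}([0,T];\HH_{-\beta})$, and satisfies
\[
\|U(t)\|_{-\beta}\leq C\|U_{0}\|_{-\alpha}\qquad\forall t\in[0,T],
\]
with $C$ independent of $U_{0}$.
\item \emph{(Uniqueness).} If $\beta+\delta<\gamma$, then (\ref{eqn:U}) has at most one weak solution of order~$\beta$.
\end{enumerate}
\end{thm}

\begin{thm}[No derivative loss]\label{thm:zygmund}
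Let $M$ be a coefficient such that
\begin{equation}
\|M(t+h)+M(t-h)-2M(t)\|\leq Lh\qquad\text{whenever }0\leq t-h<t+h\leq T.
\label{hp:zygmund}
\end{equation}
Then for every $U_{0}\in\HH_{-1/2}$ problem (\ref{eqn:U}) has a unique weak solution in $[0,T]$. This solution belongs to $C^{0}([0,T];\HH_{-1/2})$ and satisfies
\[
\|U(t)\|_{-1/2}\leq C\|U_{0}\|_{-1/2}\qquad\forall t\in[0,T],
\]
where $C$ depends only on $L$, $T$, $\mu_{1}$, $\mu_{2}$.
\end{thm}

In the next statement, solutions to (\ref{eqn:ODE}) are nonnegative and absolutely continuous in $[0,T]$, and $\mathbb{T}^{2}:=(\re/2\pi\mathbb{Z})^{2}$.

\begin{thm}[Uniqueness vs non-uniqueness]\label{thm:uniq}
There exists an absolute constant $\kappa_{0}>0$ such that the following holds for all $\omega$ and $\theta$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item \emph{(Uniqueness).} Assume that problem (\ref{eqn:ODE}) with $\kappa=12/\mu_{1}$ has only the zero solution. Then for every $M\in\PS(\omega,\theta)$ problem (\ref{eqn:U}) has at most one finite energy solution.
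\item \emph{(Non-uniqueness).} Assume that problem (\ref{eqn:ODE}) with $\kappa=\kappa_{0}$ has a nonzero solution. Then there exist a symmetric $2\times2$ matrix $a(t,x)$ and a function $u\in C^{2}([0,T]\times\mathbb{T}^{2})$, not identically zero, such that
\[
u_{tt}=\dv(a(t,x)\nabla u),\qquad u(0,x)=u_{t}(0,x)=0.
\]
The matrix is continuous together with its first space derivatives, satisfies $1/2\leq a\leq2$, and belongs to $\PS(\omega,\theta)$ as a multiplication operator.

If $\theta\equiv+\infty$, we can also require that $u\in C^{\infty}([0,T]\times\mathbb{T}^{2})$, that $u$ vanishes to infinite order at $t=0$, and that $a$ has continuous space derivatives of every order.
\end{enumerate}
\end{thm}

\subsection{Some examples}

We begin with the consequences for the abstract problem.

\begin{cor}\label{cor:abstract}
Let us consider problem (\ref{eqn:U}), and let $0\leq\alpha<\gamma<1$.
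\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item \emph{(Arbitrarily small loss).} Assume that $M\in\PS(\omega,\theta)$ and $m(\lambda)/\log\lambda\to0$. Then for every $U_{0}\in\HH_{-\alpha}$ there is a unique weak solution, and it belongs to $C^{0}([0,T];\HH_{-\beta})$ for every $\beta\in(\alpha,1)$.
\item \emph{(Log-Lipschitz coefficients).} Assume that
\begin{equation}
\|M(t)-M(s)\|\leq L_{1}|t-s|\log\left(e+\frac{1}{|t-s|}\right)\qquad\forall t\neq s.
\label{hp:LL}
\end{equation}
Then weak solutions are unique. If $U_{0}\in\HH_{-\alpha}$, $t\leq T$, and $\alpha+KL_{1}t<\gamma$, then the weak solution exists in $[0,t]$ and belongs to $C^{0}([0,t];\HH_{-\beta})$ for every $\beta\in(\alpha+KL_{1}t,1)$.
\item \emph{(Osgood's condition).} Finite energy solutions are unique for every $B$ and every coefficient with modulus of continuity $\omega$ if and only if $\omega$ satisfies (\ref{hp:osgood}).
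\end{enumerate}
\end{cor}

Now let $\Omega\subseteq\re^{n}$ be any open set. We regard $\nabla$ as a closed operator in $L^{2}$ with domain $H^{1}_{0}(\Omega)$ (Dirichlet conditions) or $H^{1}(\Omega)$ (Neumann conditions). We set $\Delta:=-\nabla^{*}\nabla$ and $V_{s}:=D((I-\Delta)^{s/2})$, so that $V_{s}=H^{s}(\re^{n})$ when $\Omega=\re^{n}$. Equation (\ref{eqn:wave}) is understood as (\ref{eqn:U}) in $L^{2}(\Omega)^{n}\times L^{2}(\Omega)$, with
\begin{equation}
U=\begin{pmatrix}\nabla u\\ \rho u_{t}\end{pmatrix},\qquad
B=\begin{pmatrix}0&\nabla\\ -\nabla^{*}&0\end{pmatrix},\qquad
M(t)=\begin{pmatrix}a&0\\ 0&1/\rho\end{pmatrix}.
\label{eqn:wave-system}
\end{equation}

\begin{cor}\label{cor:wave}
Let the symmetric matrix $a$ and the function $1/\rho$ lie between $\mu_{1}$ and $\mu_{2}$, and let them be continuous functions of time with values in $L^{\infty}(\Omega)$.
\begin{enumerate}
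\renewcommand{\labelenumi}{(\arabic{enumi})}
\item If they satisfy (\ref{hp:zygmund}), then (\ref{eqn:wave}) is well-posed in $[0,T]$, with no loss, for $(u,\rho u_{t})\in V_{1/2}\times V_{-1/2}$.
\item If they satisfy (\ref{hp:LL}), then for every $s\in(0,1]$ there exist positive numbers $k$ and $T_{*}$ such that data in $V_{s}\times V_{s-1}$ have a unique weak solution in $[0,T_{*}]$, and $(u,\rho u_{t})(t)\in V_{s-kt}\times V_{s-1-kt}$ in this interval.
\item If they have a modulus of continuity that satisfies (\ref{hp:osgood}), then uniqueness holds also locally. More precisely, a finite energy solution whose data vanish in a ball $\{|x-x_{0}|<R_{0}\}\subseteq\Omega$ vanishes for $|x-x_{0}|<R_{0}-vt$, where $v:=4\mu_{2}^{2}/\mu_{1}$.
\end{enumerate}
\end{cor}

The abstract results cover systems with no assumption on the multiplicity of the characteristics. For linear elasticity it is enough to replace $\nabla$ by the symmetric gradient. For Maxwell's equations, $B$ is the Maxwell operator with perfectly conducting boundary, and $M$ contains the inverses of the permittivity and permeability tensors.

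\subsection{Comments}

\begin{rmk}[Optimality of the derivative loss]
Scalar coefficients are a special case of ours. Therefore the examples of~\cite{GG} show that an arbitrarily small loss does occur when $1\ll m(\lambda)\ll\log\lambda$, that a finite loss does occur when $m(\lambda)\sim\log\lambda$, and that the loss can be infinite when $m(\lambda)\gg\log\lambda$. In particular, for a modulus such as $\omega(\sigma)\sim\sigma|\log\sigma|\log|\log\sigma|$, well-posedness fails while uniqueness holds.
\end{rmk}

\begin{rmk}[The size of $\ell(M)$ matters]
Let $\omega(\sigma)=\sigma^{p}$ with $p\in(0,1)$, and let $\theta(t)=k/t$, so that $m(\lambda)/\log\lambda\to k(1-p)$. For scalar coefficients the problem is well-posed with a finite loss for every $k$. For general coefficients Theorem~\ref{thm:loss} applies when $k(1-p)$ is small. On the other hand, if $\kappa_{0}k(1-p)\geq1$, then $(\kappa_{0}(1-p)t)^{1/(1-p)}$ solves (\ref{eqn:ODE}) with $\kappa=\kappa_{0}$, and uniqueness can fail. Hence the smallness assumption in Theorem~\ref{thm:loss} cannot be removed.
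\end{rmk}

\begin{rmk}[The exponent $1/2$]
No other exponent is possible in Theorem~\ref{thm:zygmund}. Let $\eta$ have compact support, be smooth outside the origin, satisfy $|\eta|\leq1/2$, and coincide with $\pm y\log|y|$ near $y=0$. Then $b(t,x):=1+\eta(x-t)$ and $1/b$ satisfy the Zygmund condition. Every solution to $u_{t}+bu_{x}=0$ solves (\ref{eqn:wave}) with $a=1/\rho=b$. In the variable $y=x-t$, for small $y>0$, the flow is $\Phi_{t}(y)=y^{\exp(\pm t)}$. The $H^{s}$ norm of a high frequency packet concentrated at $y$ is asymptotically multiplied by $\Phi_{t}'(y)^{1/2-s}$. If $s\neq1/2$, this factor is unbounded as $y\to0^{+}$ for one of the two signs.

For this transport equation, Theorem~\ref{thm:zygmund} reflects the result of H.~M.~Reimann~\cite{Reimann} that Zygmund vector fields on the line generate quasisymmetric flows.
\end{rmk}

\section{Energy estimates with derivative loss}\label{sec:loss}

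In this section we prove Theorem~\ref{thm:loss}.

\subsection{Dyadic averages in time}

Let us set $m_{k}:=m_{M}(2^{k})$ and $N_{k}:=M_{k+1}-M_{k}$. We define $r_{k}(t):=r(t,2^{k})$ for $t\geq0$, $r_{k}(t):=\mu_{2}2^{k}$ for $-2^{-k}\leq t<0$, and $r_{k}(t):=0$ for $t<-2^{-k}$. Then $\int_{-\infty}^{T}r_{k}=\mu_{2}+m_{k}$, and for every $t$ we have
\begin{equation}
\|M_{k}'\|\leq r_{k},\qquad
\|M-M_{k}\|\leq2^{-k}r_{k},\qquad
2^{k}\|N_{k}\|+\|N_{k}'\|\leq2(r_{k}+r_{k+1}).
\label{est:Mk}
\end{equation}
For $t\geq0$ the sequence $r_{k}(t)$ is nondecreasing.

Given a uniformly continuous function $W:(-\infty,T]\to\HH$, we set
\[
X_{k}(t):=2^{k}\sup\left\{\|W(b)-W(a)\|:b-2^{-k}\leq a\leq b\leq t\right\}.
\]
This quantity is nondecreasing in $t$ and, by the triangle inequality, also in $k$. We consider the backward averages
\[
(S_{k}F)(t):=2^{k}\int_{t-2^{-k}}^{t}F(\tau)\,d\tau,\qquad W_{k}:=S_{k}^{2}W,\qquad P_{k}:=W_{k}'.
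\]
The function $W_{k}$ is of class $C^{2}$, and at every time
\begin{equation}
\|P_{k}\|\leq X_{k},\qquad\|P_{k}'\|\leq2^{k+1}X_{k},\qquad\|W-W_{k}\|\leq2^{1-k}X_{k}.
\label{est:Pk}
\end{equation}
Writing $W=W_{k}+(W-W_{k})$, we deduce that
\begin{equation}
\left\|\int_{a}^{b}G\,dW\right\|\leq
\int_{a}^{b}\left(\|G\|+2^{1-k}\|G'\|\right)X_{k}\,d\tau
+2^{1-k}\left(\|G(a)\|+\|G(b)\|\right)X_{k}(b)
\label{est:GdW}
\end{equation}
for every $k$ and every continuous and piecewise $C^{1}$ function $G$.

\begin{lemma}\label{lemma:Z}
Assume that $\ell(M)<+\infty$, and that $X_{k}(T)\leq\Theta2^{\beta k}$ for every $k$, with $\beta\in[0,1)$. Then the following statements hold true, with constants independent of $W$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item For all $a<b\leq T$ we have
\begin{equation}
\left\|\int_{a}^{b}N_{k}\,dW\right\|\leq C\Theta(k+1)2^{(\beta-1)k}.
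\label{est:NdW}
\end{equation}
In particular, the limit (\ref{defn:Z}) exists uniformly in $(-\infty,T]$.
\item If $W'=U_{0}+BZ$ in $(-\infty,T]$ for some $U_{0}\in\HH_{-1}$, then $\|W'(t)\|_{-\beta'}\leq C\Theta$ for every $t\leq T$ and every fixed $\beta'\in(\beta,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Estimate (\ref{est:NdW}) follows from (\ref{est:GdW}) and (\ref{est:Mk}), because $\|N_{k}\|\leq\mu_{2}$ and $m_{k}\leq C(k+1)$.

If $b-a\leq2^{-j}$, then after subtracting $W(a)$ from $W$ we see that $\int_{a}^{b}M_{j}\,dW$ has norm at most $(2\mu_{2}+m_{j})2^{-j}X_{j}(T)$. Adding (\ref{est:NdW}) for $k\geq j$ we obtain $\|Z(b)-Z(a)\|\leq C\Theta(j+1)2^{(\beta-1)j}$. Since $W'-P_{j}=B(Z-S_{j}^{2}Z)$, it follows that $P_{j}\to W'$ in $\HH_{-1}$, and that
\[
\|P_{j+1}-P_{j}\|_{-1}\leq C\Theta(j+1)2^{(\beta-1)j},\qquad
\|P_{j+1}-P_{j}\|\leq C\Theta2^{\beta j}.
\]
By interpolation $\|P_{j+1}-P_{j}\|_{-\beta'}\leq C\Theta(j+1)2^{(\beta-\beta')j}$. This is summable, and $\|P_{0}\|\leq\Theta$.
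\end{proof}

\subsection{The a priori estimate}

\begin{prop}\label{prop:apriori}
For every $\gamma\in(0,1)$ there exists $K=K(\gamma,\mu_{1},\mu_{2})$ with the following property. Assume that $\ell(M)<+\infty$, that $0<\beta\leq\gamma$, and that $W:(-\infty,T]\to\HH$ satisfies
\begin{equation}
\sum_{k=0}^{\infty}2^{-\beta k}e^{Km_{k}}X_{k}(T)<+\infty.
\label{hp:finite}
\end{equation}
Assume also that $W'=U_{0}+BZ$ in $(-\infty,T]$, with $U_{0}\in\HH_{-1}$ and $Z$ given by (\ref{defn:Z}). Then
\begin{equation}
\sum_{k=0}^{\infty}2^{-\beta k}X_{k}(T)\leq K\sum_{k=0}^{\infty}2^{-\beta k}e^{Km_{k}}X_{k}(0).
\label{th:apriori}
\end{equation}
\end{prop}

\begin{proof}
In this proof $C$ depends only on $\mu_{1}$ and $\mu_{2}$. We set $p_{k}(t):=\sup_{\tau\leq t}\|P_{k}(\tau)\|$.

\paragraph{\textmd{\textit{The averages control the increments}}}

The value $(S_{k}F)(t)$ is the mean of the values of $S_{k+1}F$ at $t$ and at $t-2^{-k-1}$. Hence $W_{k}(t)$ is a convex combination of values of $W_{k+1}$ in $[t-2^{-k},t]$, and therefore $\|W_{k+1}-W_{k}\|\leq2^{-k}p_{k+1}$. From $W=W_{j}+\sum_{k\geq j}(W_{k+1}-W_{k})$ we obtain
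\begin{equation}
X_{j}(t)\leq4\sum_{k\geq j}2^{j-k}p_{k}(t).
\label{est:X-p}
\end{equation}

\paragraph{\textmd{\textit{The commutator}}}

Let us set $Q_{j}:=(S_{j}^{2}Z)'$ and $R_{j}:=Q_{j}-M_{j}P_{j}$. The operator $S_{j}^{2}$ is the convolution with a tent function $\varphi_{j}$, supported in $[0,2^{1-j}]$, such that $0\leq\varphi_{j}\leq2^{j}$ and $|\varphi_{j}'|\leq4^{j}$. Let $I(t):=[t-2^{1-j},t]$. Since the limit (\ref{defn:Z}) is uniform, we have
\[
R_{j}(t)=\int_{I(t)}G\,dW+\sum_{k\geq j}\int_{I(t)}G_{k}\,dW,
\]
where
\[
G(\tau):=\varphi_{j}(t-\tau)(M_{j}(\tau)-M_{j}(t)),\qquad G_{k}(\tau):=\varphi_{j}(t-\tau)N_{k}(\tau).
\]
These functions vanish at the endpoints of $I(t)$, and by (\ref{est:Mk}) they satisfy
\begin{align*}
\|G(\tau)\|+2^{1-j}\|G'(\tau)\|&\leq3\cdot2^{j}\int_{\tau}^{t}r_{j}(s)\,ds+2r_{j}(\tau),\\
\|G_{k}(\tau)\|+2^{1-k}\|G_{k}'(\tau)\|&\leq6\cdot2^{j-k}(r_{k}(\tau)+r_{k+1}(\tau)).
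\end{align*}
We apply (\ref{est:GdW}) with index $j$ to $G$, and with index $k$ to $G_{k}$. Since $X_{k}(\tau)$ is monotone in both $k$ and $\tau$, we find
\begin{equation}
\|R_{j}(t)\|\leq C\int_{I(t)}\sum_{k\geq j}2^{j-k}r_{k}(\tau)X_{k}(\tau)\,d\tau.
\label{est:Rj}
\end{equation}

\paragraph{\textmd{\textit{The approximate energies}}}

The equation gives $P_{j}'=BQ_{j}$. Both $P_{j}'$ and $Q_{j}$ take their values in $\HH$, and hence $(P_{j}',Q_{j})=0$ by (\ref{eqn:skew}). Therefore
\[
\frac{d}{dt}(M_{j}P_{j},P_{j})=(M_{j}'P_{j},P_{j})-2(R_{j},P_{j}')
\leq X_{j}\left(r_{j}X_{j}+2^{j+2}\|R_{j}\|\right).
\]
We integrate from time $0$, and we use (\ref{est:Rj}) and Fubini's theorem. The length of $I(t)$ compensates the factor $2^{j}$, and negative times contribute $\int_{-\infty}^{0}r_{k}X_{k}\leq\mu_{2}X_{k}(0)$. For every $t\in[0,T]$ we obtain
\begin{equation}
p_{j}(t)^{2}\leq CX_{j}(t)\sum_{k\geq j}2^{j-k}Y_{k}(t),
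\qquad\text{where}\quad
Y_{k}(t):=X_{k}(0)+\int_{0}^{t}r_{k}X_{k}\,d\tau.
\label{est:pj}
\end{equation}

\paragraph{\textmd{\textit{Solving the triangular system}}}

Given a nonnegative nondecreasing sequence $w=\{w_{k}\}$, we set $|y|_{w}:=\sum_{k}w_{k}2^{-\gamma k}y_{k}$ for every nonnegative sequence $y$. The map that sends $y$ to the sequence $\sum_{k\geq j}2^{j-k}y_{k}$ increases $|y|_{w}$ at most by the factor $q:=(1-2^{\gamma-1})^{-1}$. Thus (\ref{est:X-p}), (\ref{est:pj}) and the Cauchy--Schwarz inequality give
\[
|X(t)|_{w}\leq4q\,|p(t)|_{w}\leq Cq^{3/2}\,|X(t)|_{w}^{1/2}\,|Y(t)|_{w}^{1/2}.
\]
If $w$ is bounded, then $|X(t)|_{w}$ is finite by (\ref{hp:finite}). With $K:=C^{2}q^{3}$ we deduce that
\begin{equation}
|X(t)|_{w}\leq K|X(0)|_{w}+K\int_{0}^{t}|X(\tau)|_{w\,r(\tau)}\,d\tau,
\label{est:iterate}
\end{equation}
where $w\,r(\tau)$ is the sequence $w_{k}r_{k}(\tau)$. By monotone convergence the same holds when $w$ is unbounded.

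The sequence $w\,r(\tau)$ is again nondecreasing, so that (\ref{est:iterate}) can be iterated. After $n$ steps we arrive at
\[
|X(T)|_{w}\leq K\sum_{k}w_{k}2^{-\gamma k}X_{k}(0)\sum_{i<n}\frac{(Km_{k})^{i}}{i!}
+\sum_{k}w_{k}2^{-\gamma k}\frac{(Km_{k})^{n}}{n!}X_{k}(T).
\]
We choose $w_{k}:=2^{(\gamma-\beta)k}$. By (\ref{hp:finite}) and dominated convergence the last sum tends to $0$ as $n\to+\infty$, and (\ref{th:apriori}) follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:loss}}\label{sec:existence}

Let $K$ be as in Proposition~\ref{prop:apriori}. For every $\ep>0$ we have $e^{Km_{k}}\leq C_{\ep}2^{(\delta+\ep)k}$.

\paragraph{\textmd{\textit{Uniqueness}}}

Let $U$ be a weak solution of order $\beta$ with $U_{0}=0$, and let us extend $W$ by zero for $t<0$. Then $X_{k}(0)=0$ and $X_{k}(T)\leq C2^{\beta k}$. If $\beta+\delta<\gamma$, then (\ref{hp:finite}) holds with exponent $\gamma$, and (\ref{th:apriori}) gives $W\equiv0$.

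\paragraph{\textmd{\textit{Approximate solutions}}}

Let $U_{0}^{n}\in\HH$ converge to $U_{0}$ in $\HH_{-\alpha}$, with $\|U_{0}^{n}\|_{-\alpha}\leq\|U_{0}\|_{-\alpha}$. The restriction of $M_{n}$ to $[0,T]$ is a coefficient of class $C^{1}$. By the classical theory~\cite{Kato}, problem (\ref{eqn:U}) with this coefficient and datum $U_{0}^{n}$ has a solution $U^{n}\in C^{0}([0,T];\HH)$. For $t<0$ we set $U^{n}(t):=e^{tBM_{n}(0)}U_{0}^{n}$. This group preserves the quadratic form of $M_{n}(0)$, and hence it is bounded by $(\mu_{2}/\mu_{1})^{1/2}$. We denote by $W^{n}$, $Z^{n}$, $X_{k}^{n}$ the quantities associated with $U^{n}$.

We claim that, for $h\in(0,1]$ and $b-h\leq a\leq b\leq0$,
\begin{equation}
\|W^{n}(b)-W^{n}(a)\|\leq C\left\|\min\{h,\jB^{-1}\}U_{0}^{n}\right\|.
\label{est:past}
\end{equation}
Indeed, let us split $U_{0}^{n}=U^{\flat}+U^{\sharp}$ according to the spectral sets $\jB\leq2/h$ and $\jB>2/h$. The first part contributes at most $Ch\|U^{\flat}\|$. The second part can be written as $BM_{n}(0)V$ with $\|V\|\leq C\|U^{\sharp}\|_{-1}$, and it contributes $(e^{bBM_{n}(0)}-e^{aBM_{n}(0)})V$. This proves (\ref{est:past}), and in particular $X_{k}^{n}(0)\leq C2^{\alpha k}\|U_{0}\|_{-\alpha}$.

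Since $M_{n}$ is an average of forward translates of $M$, and $r(t,\lambda)=0$ for $t\geq T$, we have $m_{M_{n}}\leq m_{M}$. For fixed $n$ both $m_{M_{n}}(2^{k})$ and $X_{k}^{n}(T)$ are bounded in $k$, so that Proposition~\ref{prop:apriori} applies to $W^{n}$. For every $\beta\in(\alpha+\delta,\gamma]$, and hence for every $\beta\in(\alpha+\delta,1)$, we obtain the first of the estimates
\begin{equation}
X_{k}^{n}(T)\leq C2^{\beta k}\|U_{0}\|_{-\alpha},
\qquad
\|U^{n}(t)\|_{-\beta}\leq C\|U_{0}\|_{-\alpha},
\label{est:approx}
\end{equation}
with $C$ independent of $n$. The second one follows from the first one, used with a slightly smaller exponent, and from Lemma~\ref{lemma:Z}.

\paragraph{\textmd{\textit{Passing to the limit}}}

The functions $W^{n}$ are bounded and equicontinuous in $[0,T]$. Up to a subsequence, $W^{n}(t)\rightharpoonup W(t)$ in $\HH$ for every $t\in[0,T]$, and $W\in C^{0,1-\beta}([0,T];\HH)$. For $n>k$ we have
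\[
Z^{n}(t)=\int_{0}^{t}M_{k}\,dW^{n}+\sum_{i=k}^{n-1}\int_{0}^{t}N_{i}\,dW^{n}.
\]
For fixed $k$ the first term converges weakly to $\int_{0}^{t}M_{k}\,dW$. By (\ref{est:NdW}) the sum tends to $0$ as $k\to+\infty$, uniformly in $n$. Hence $Z^{n}(t)\rightharpoonup Z(t)$, with $Z$ given by (\ref{defn:Z}). It follows that $U^{n}(t)\rightharpoonup U(t):=U_{0}+BZ(t)$ in $\HH_{-1}$, and that $W$ is the primitive of $U$.

Thus $U$ is a weak solution, and it inherits (\ref{est:approx}). It is continuous in $\HH_{-1}$ and bounded in $\HH_{-\beta}$ for every $\beta\in(\alpha+\delta,1)$. By interpolation it is continuous in all these spaces.
\hfill$\Box$

\section{Energy estimates without derivative loss}\label{sec:zygmund}

In this section we prove Theorem~\ref{thm:zygmund}. We use two classical facts. The first one is that (\ref{hp:zygmund}) implies (\ref{hp:LL}), with $L_{1}$ depending only on $L$, $T$, $\mu_{2}$ (see~\cite{Zygmund}). The second one is Young's inequality~\cite{Young}. Let $F$ and $G$ be H\"older continuous with exponents $p$ and $q$ such that $p+q>1$, and with values in two Banach spaces paired by a bounded bilinear map. Then for every $\xi\in[a,b]$
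\begin{equation}
\left\|\int_{a}^{b}F\,dG-F(\xi)(G(b)-G(a))\right\|\leq C[F]_{p}[G]_{q}(b-a)^{p+q}.
\label{est:young}
\end{equation}

\paragraph{\textmd{\textit{Reductions}}}

Uniqueness is contained in statement~(2) of Corollary~\ref{cor:abstract}, whose proof uses only Theorem~\ref{thm:loss}. Young's integral is additive, so that weak solutions in consecutive intervals can be glued. We can therefore assume that $KL_{1}T<1/6$, where $K$ corresponds to $\gamma=3/4$.

Let $\|U_{0}\|_{-1/2}\leq1$, and let $U^{n}$ be the approximate solutions of Section~\ref{sec:existence} with $\alpha=1/2$. It is enough to show that
\begin{equation}
\|U^{n}(t)\|_{-1/2}\leq C\qquad\forall t\in[0,T-2^{-n}].
\label{th:goal}
\end{equation}
Indeed, this bound passes to the weak limit for $t<T$, and then extends to $t=T$ by continuity in $\HH_{-1}$. If $U_{0}\in\HH$, the solution is continuous in $\HH_{-1/2}$ by Theorem~\ref{thm:loss} with $\alpha=0$. Continuity for general data follows by density.

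From now on we write $U$, $W$, $Z$, $M$ for $U^{n}$, $W^{n}$, $Z^{n}$, $M_{n}(\max\{t,0\})$, and we consider times $t\in[0,T-2^{-n}]$. In this interval $M$ satisfies (\ref{hp:zygmund}). On the whole line $M$ is piecewise $C^{1}$, and H\"older continuous with exponent $5/6$ uniformly in $n$. For $h\in(0,1]$ we set
\[
D(t,h):=W(t)-W(t-h),\qquad Q(t,h):=Z(t)-Z(t-h),
\]
and
\[
\NN(t):=\int_{0}^{1}\|D(t,h)\|^{2}\,\frac{dh}{h^{2}}.
\]
The function $\NN$ is bounded, for the moment not uniformly in $n$. From (\ref{est:approx}) with $\beta=2/3$, and from (\ref{est:young}), we know that
\begin{equation}
\|D(t,h)\|\leq Ch^{1/3},\qquad\|Q(t,h)-M(t)D(t,h)\|\leq Ch^{7/6}.
\label{est:DQ}
\end{equation}

\paragraph{\textmd{\textit{From time regularity to space regularity}}}

For $s\in(0,1]$ the integral $\int_{0}^{1}\min\{h,s\}^{2}h^{-2}\,dh$ lies between $s$ and $2s$. Hence (\ref{est:past}) gives $\NN(0)\leq C$.

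Averaging the equality $U(t)-U(t-\sigma)=BQ(t,\sigma)$ over $\sigma\in(0,h)$, we find
\[
U(t)=\frac{D(t,h)}{h}+\frac{1}{h}B\int_{0}^{h}Q(t,\sigma)\,d\sigma,
\]
and therefore
\[
\frac{1}{h}\left\|\min\{h,\jB^{-1}\}U(t)\right\|\leq
\frac{\|D(t,h)\|}{h}+\frac{1}{h}\int_{0}^{h}\frac{\|Q(t,\sigma)\|}{\sigma}\,d\sigma.
\]
We take the norm in $L^{2}((0,1))$. By Hardy's inequality and (\ref{est:DQ}) we obtain $\|U(t)\|_{-1/2}^{2}\leq C(1+\NN(t))$. It remains to estimate $\NN(t)$.

\paragraph{\textmd{\textit{An exact identity}}}

Let us set
\[
E(t,h):=2(Q,D)-(M(t)D,D),\qquad F(t,h):=\bigl((M(t)-M(t-h))D,D\bigr).
\]
Since $\partial_{t}D=BQ$ belongs to $\HH$, from (\ref{eqn:skew}) we have $(Q,\partial_{t}D)=0$. Moreover $\partial_{t}Q=M(t)U(t)-M(t-h)U(t-h)$, so that
\[
\partial_{t}E=2\bigl((M(t)-M(t-h))U(t-h),D\bigr)-(M'(t)D,D).
\]
Since $\partial_{h}D=U(t-h)$, this can be written as
\begin{equation}
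\partial_{t}E=\partial_{h}F-\bigl((M'(t)+M'(t-h))D,D\bigr).
\label{eqn:identity}
\end{equation}

We multiply (\ref{eqn:identity}) by $h^{-2}$, and we integrate over $(0,t)\times(0,1)$. For fixed $n$ we have $E=O(h^{2})$ and $F=O(h^{3})$, and hence the integration by parts produces no boundary term at $h=0$. With
\[
\EE(t):=\int_{0}^{1}E(t,h)\,\frac{dh}{h^{2}},
\qquad
\Gamma_{h}(t):=M(t)+M(t-h)-\frac{2}{h}\int_{t-h}^{t}M(\tau)\,d\tau,
\]
the result is
\begin{equation}
\EE(t)-\EE(0)=\int_{0}^{t}F(\tau,1)\,d\tau-
\int_{0}^{1}\frac{dh}{h^{2}}\int_{0}^{t}\bigl(\Gamma_{h}'(\tau)D(\tau,h),D(\tau,h)\bigr)\,d\tau.
\label{eqn:EE}
\end{equation}
By (\ref{est:DQ}) we have $|F(\tau,1)|\leq C$ and $|E-(M(t)D,D)|\leq Ch^{3/2}$, so that
\begin{equation}
\EE(0)\leq C,\qquad\EE(t)\geq\mu_{1}\NN(t)-C.
\label{est:EE}
\end{equation}

\paragraph{\textmd{\textit{Estimate of the error term}}}

Let us fix $t$, and let us set $d(h)^{2}:=\int_{0}^{t}\|D(\tau,h)\|^{2}\,d\tau$. We claim that
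\begin{equation}
\left|\int_{0}^{t}(\Gamma_{h}'D,D)\,d\tau\right|\leq Ch^{3/2}+CL\,d(h)\sum_{k=0}^{\infty}d(2^{-k}h).
\label{est:error}
\end{equation}

Let $\Phi(\tau)$ be the linear functional on $\LL(\HH)$ defined by $\langle G,\Phi(\tau)\rangle:=(GD(\tau,h),D(\tau,h))$. Since $D(\tau,h)-D(\tau-\sigma,h)=D(\tau,\sigma)-D(\tau-h,\sigma)$, we have
\begin{multline}
\|\Phi(\tau)-\Phi(\tau-\sigma)\|\\
\leq\bigl(\|D(\tau,\sigma)\|+\|D(\tau-h,\sigma)\|\bigr)\bigl(\|D(\tau,h)\|+\|D(\tau-\sigma,h)\|\bigr).
\label{est:Phi}
\end{multline}

We split $[0,t]$ into the intervals $[ih,(i+1)h]$, with $i\geq1$, that it contains, and at most two further intervals of length at most $h$. We know that $\|\Phi\|\leq Ch^{2/3}$, $[\Phi]_{1/3}\leq Ch^{1/3}$, and $[\Gamma_{h}]_{5/6}\leq C$. Hence, by (\ref{est:young}), each of the two further intervals contributes at most $Ch^{3/2}$.

Now let $I=[ih,(i+1)h]\subseteq[h,t]$. By (\ref{hp:zygmund}), in $I$ we have $\|\Gamma_{h}\|\leq Lh$, and $\Gamma_{h}$ satisfies (\ref{hp:zygmund}) with constant $4L$. Let $\mathcal{D}_{k}$ be the partition of $I$ into $2^{k}$ equal intervals, and let
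\[
s_{k}:=\sum_{J\in\mathcal{D}_{k}}|J|\,\bigl\langle(\Gamma_{h}')_{J},\Phi_{J}\bigr\rangle,
\]
where the index $J$ denotes the average over $J$. Then $s_{k}\to\int_{I}(\Gamma_{h}'D,D)\,d\tau$, and $|s_{0}|\leq2L\int_{I}\|D\|^{2}\,d\tau$. If $J^{-}$ and $J^{+}$ are the left and right halves of $J$, then
\[
s_{k+1}-s_{k}=\sum_{J\in\mathcal{D}_{k}}\frac{|J|}{4}\,
\bigl\langle(\Gamma_{h}')_{J^{+}}-(\Gamma_{h}')_{J^{-}},\Phi_{J^{+}}-\Phi_{J^{-}}\bigr\rangle.
\]
The first entry is a second difference of $\Gamma_{h}$ divided by its step $\sigma:=2^{-k-1}h$, and therefore its norm is at most $4L$. It follows that
\[
|s_{k+1}-s_{k}|\leq2L\sum_{J\in\mathcal{D}_{k}}\int_{J^{+}}\|\Phi(\tau)-\Phi(\tau-\sigma)\|\,d\tau.
\]
By (\ref{est:Phi}), the sum of the right-hand sides over all the intervals $I$ is at most $8L\,d(\sigma)d(h)$. This proves (\ref{est:error}).

\paragraph{\textmd{\textit{Conclusion}}}

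A change of variable gives
\[
\int_{0}^{1}d(2^{-k}h)^{2}\,\frac{dh}{h^{2}}\leq2^{-k}\int_{0}^{1}d(h)^{2}\,\frac{dh}{h^{2}}=2^{-k}\int_{0}^{t}\NN(\tau)\,d\tau.
\]
We insert (\ref{est:error}) into (\ref{eqn:EE}), and we use the Cauchy--Schwarz inequality and (\ref{est:EE}). Since $\sum_{k}2^{-k/2}$ converges, we obtain
\[
\NN(t)\leq C+C\int_{0}^{t}\NN(\tau)\,d\tau.
\]
Gronwall's lemma yields $\NN(t)\leq C$, and hence (\ref{th:goal}).
\hfill$\Box$

\section{Uniqueness of finite energy solutions}\label{sec:uniqueness}

In this section we prove statement~(1) of Theorem~\ref{thm:uniq}. Let $U$ be a finite energy solution with $U_{0}=0$. By linearity we can assume that $\|U(t)\|\leq1$. Since $U=BZ$, from (\ref{eqn:skew}) we have $(U,Z)=0$.

For every $\ep>0$ the function $g$ is Lipschitz continuous with respect to $\sigma\geq\ep$, uniformly in $t$. Let $\sigma=\sigma_{\ep}$ be the solution to
\[
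\sigma'=\frac{12}{\mu_{1}}\,g(t,\sigma),\qquad\sigma(0)=\ep.
\]
As $\ep\to0^{+}$ these functions decrease to a solution to (\ref{eqn:ODE}), and hence they tend to $0$ uniformly in $[0,T]$. In particular $0\leq\sigma'\leq1$ if $\ep$ is small. Let us set
\[
\widehat{M}(t):=\frac{1}{\sigma(t)}\int_{t}^{t+\sigma(t)}M(\tau)\,d\tau.
\]
Then $\sigma\widehat{M}'=M(t+\sigma)-M(t)+\sigma'(M(t+\sigma)-\widehat{M})$. The oscillation of $M$ in $[t,t+\sigma]$ is at most $g(t,\sigma)$, and therefore
\begin{equation}
\|M-\widehat{M}\|\leq g(t,\sigma),\qquad\|\widehat{M}'\|\leq\frac{2g(t,\sigma)}{\sigma}.
\label{est:Mhat}
\end{equation}

Let us set $R:=Z-\widehat{M}W$ and
\[
E:=2(Z,W)-(\widehat{M}W,W)=(\widehat{M}W,W)+2(R,W).
\]
These functions vanish at $t=0$, and almost everywhere
\begin{equation}
\begin{aligned}
R'&=(M-\widehat{M})U-\widehat{M}'W,\\
E'&=2(Z,U)+2((M-\widehat{M})U,W)-(\widehat{M}'W,W).
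\end{aligned}
\label{eqn:RE}
\end{equation}
Now we consider
\[
w(t):=\max_{0\leq\tau\leq t}\|W(\tau)\|,
\qquad
I(t):=\int_{0}^{t}\left(\|\widehat{M}'\|\,w+\|M-\widehat{M}\|\right)d\tau.
\]
From (\ref{eqn:RE}) we obtain $\|R\|\leq I$ and $E\leq2wI$. It follows that $\mu_{1}\|W\|^{2}\leq4wI$, and hence $w\leq4I/\mu_{1}$.

We claim that $w<\sigma$ in $[0,T]$. This is true at $t=0$. If $t$ is the first time at which $w(t)=\sigma(t)$, then (\ref{est:Mhat}) gives
\[
w(t)\leq\frac{4}{\mu_{1}}\int_{0}^{t}3g(\tau,\sigma(\tau))\,d\tau=\sigma(t)-\ep,
\]
which is absurd. Letting $\ep\to0^{+}$ we conclude that $W\equiv0$.
\hfill$\Box$

\section{Counterexamples}\label{sec:counter}

In this section we prove statement~(2) of Theorem~\ref{thm:uniq}. We write
\[
g_{\lambda}(t):=\lambda\,g(t,1/\lambda)=\min\{\lambda\,\omega(1/\lambda),\theta(t)\}.
\]
We call \emph{$\lambda$-period} any interval $[b,b+2\pi/\lambda]$ with $\lambda b\in2\pi\mathbb{Z}$.

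\subsection{Building blocks}

The first block changes the amplitude of a mode. It is a variant of the one in~\cite{DGCS}.

\begin{lemma}[Amplification and damping]\label{lemma:block}
There exists an absolute constant $C_{*}$ with the following property. For every $\lambda$-period $J$ and every $\ep\in[-1,1]$, there exist smooth functions $c$ and $f$ in $J$ such that $f''+\lambda^{2}cf=0$ and
\begin{itemize}
\item $c=1$ near the endpoints of $J$, and $|c'|\leq C_{*}|\ep|\lambda$,
\item $f=\sin(\lambda t)$ near the left endpoint, and $f=e^{\ep}\sin(\lambda t)$ near the right endpoint,
\item $|f^{(i)}|\leq C_{i}\lambda^{i}$ for every $i\geq0$, with absolute constants $C_{i}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let us fix $\psi\in C^{\infty}(\re)$ equal to $0$ for $s\leq\pi/6$ and equal to $1$ for $s\geq5\pi/6$. With $s:=\lambda(t-\min J)$, it is enough to take
\[
f:=e^{\ep\psi(s)}\sin s,\qquad c:=1-2\ep\psi'(s)\cot s-\ep\psi''(s)-\ep^{2}\psi'(s)^{2}.\qedhere
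\]
\end{proof}

The second block allows a large mode to act as a source for a small one. Matrices of this type occur in elliptic counterexamples, in particular in the work of S.~Krymskii, A.~Logunov and F.~Pagano on rapidly decaying solutions in cylinders.

\begin{lemma}[Transfer]\label{lemma:transfer}
Let $k$ and $l$ be positive integers, let $p$, $q$, $e$ be real numbers with $p\neq0$, and let $u(y,z):=p\cos(ky)+q\cos(lz)$. Let $E$ be the symmetric matrix with $E_{22}:=0$ and
\[
E_{11}:=\frac{e}{pk^{2}}\left(\frac{2q}{p}\sin^{2}(lz)-\cos(ky)\cos(lz)\right),
\qquad
E_{12}:=-\frac{2e}{pkl}\sin(ky)\sin(lz).
\]
Then $\dv(E\nabla u)=e\cos(lz)$.
\end{lemma}

\begin{proof}
We have
\[
E\nabla u=e\left(\frac{1}{k}\sin(ky)\cos(ky)\cos(lz),\ \frac{2}{l}\sin^{2}(ky)\sin(lz)\right),
\]
whose divergence is $e(\cos(2ky)+2\sin^{2}(ky))\cos(lz)=e\cos(lz)$.
\end{proof}

\subsection{Descent from infinite frequency}

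Let us set $\lambda_{n}:=2^{2^{n}}$, so that $\lambda_{n}=\lambda_{n-1}^{2}$.

\begin{prop}\label{prop:descent}
There exists an absolute constant $\Lambda$ with the following property. Let $d_{n}\geq5$ be a nondecreasing sequence, and let $\tau_{n}$ decrease to $0$. Assume that for all large $n$
\begin{equation}
\int_{\tau_{n}}^{\tau_{n-1}}g_{\lambda_{n}}(t)\,dt\geq\Lambda\,d_{n}\log\lambda_{n}.
\label{hp:descent}
\end{equation}
Then there exist $a$ and $u$ as in the first part of statement~(2) of Theorem~\ref{thm:uniq}. If $d_{n}\to+\infty$, they have also the further regularity described in the second part.
\end{prop}

\begin{proof}
Let $y_{n}$ denote the variable $x_{1}$ if $n$ is even, and the variable $x_{2}$ if $n$ is odd. The functions
\[
v_{n}(t,x):=\lambda_{n}^{-4d_{n}}\sin(\lambda_{n}t)\cos(\lambda_{n}y_{n})
\]
solve the equation with $a=I$. Let $n_{0}$ be large. For $n>n_{0}$ we construct smooth $a$ and $u$ in $[\tau_{n},\tau_{n-1}]\times\mathbb{T}^{2}$ such that $(a,u)=(I,v_{n})$ near $\tau_{n}$ and $(a,u)=(I,v_{n-1})$ near $\tau_{n-1}$. We complete the definition by $(a,u):=(I,v_{n_{0}})$ for $t\geq\tau_{n_{0}}$, and $(a,u):=(I,0)$ for $t=0$.

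Let us fix $n$, and let us write $\lambda:=\lambda_{n}$, $\nu:=\lambda_{n-1}$, $d:=d_{n-1}$, $y:=y_{n}$, $z:=y_{n-1}$. The amplitude of $v_{n-1}$ is $\lambda^{-2d}$.

\paragraph{\textmd{\textit{Available growth}}}

To every $\lambda$-period $J\subseteq[\tau_{n},\tau_{n-1}]$ we associate the number
\[
\ep_{J}:=\frac{g_{\lambda}(\max J)}{4\pi C_{*}\lambda},
\]
which is at most $1$ if $n$ is large. Since $g_{\lambda}$ is nonincreasing and bounded by $\lambda\,\omega(1/\lambda)$, we have
\[
\sum_{J}\ep_{J}\geq\frac{1}{8\pi^{2}C_{*}}\left(\int_{\tau_{n}}^{\tau_{n-1}}g_{\lambda}(t)\,dt-4\pi\omega(1/\lambda)\right).
\]
We choose $\Lambda:=48\pi^{2}C_{*}$. Then for large $n$
\begin{equation}
\sum_{J}\ep_{J}\geq5d_{n}\log\lambda+5.
\label{est:capacity}
\end{equation}

\paragraph{\textmd{\textit{The four phases}}}

We go through the periods in increasing order.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
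\item \emph{Amplification.} We take $a$ diagonal, with entry $1$ in the direction $z$. The entry in the direction $y$ is the function $c(t)$ of Lemma~\ref{lemma:block} with $\ep=\ep_{J}$. We continue until the amplitude has grown from $\lambda^{-4d_{n}}$ to exactly $\lambda^{-d}$, reducing $\ep$ in the last period if necessary.

\item \emph{Creation.} In the next period we choose an interval $J'$ of length $1/\lambda$ where $\sin(\lambda t)\geq1/2$. Let $\chi$ be a smooth function that passes from $0$ to $1$ in the interior of $J'$, with $|\chi^{(i)}|\leq C_{i}\lambda^{i}$. We set
\[
u:=p(t)\cos(\lambda y)+q(t)\cos(\nu z),\qquad
p:=\lambda^{-d}\sin(\lambda t),\quad q:=\lambda^{-2d}\chi\sin(\nu t).
\]
Then $u_{tt}-\Delta u=e(t)\cos(\nu z)$, where $e:=q''+\nu^{2}q$ is supported in the interior of $J'$. The equation holds with $a:=I+E$, where $E$ is given by Lemma~\ref{lemma:transfer} in $J'$, and $E:=0$ in the rest of the period.

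\item \emph{Damping.} We proceed as in (i), but with $\ep=-\ep_{J}$, until the amplitude of the mode $\cos(\lambda y)$ is exactly $\lambda^{-3d}$. The mode $v_{n-1}$ depends only on $t$ and $z$, and hence it is not affected.

\item \emph{Removal.} In the next period we choose an interval $J'$ of length $1/\lambda$ whose distance from the zeros of $\sin(\nu t)$ is at least $1/\lambda$. This is possible because these zeros are $\pi/\sqrt{\lambda}$ apart. With $\chi$ as in (ii) we set
\[
u:=p(t)\cos(\nu z)+q(t)\cos(\lambda y),\quad
p:=\lambda^{-2d}\sin(\nu t),\quad q:=\lambda^{-3d}(1-\chi)\sin(\lambda t).
\]
We define $a:=I+E$ as in (ii), with $e:=q''+\lambda^{2}q$ and with the roles of the two variables exchanged. After this period we keep $(a,u)=(I,v_{n-1})$.
\end{enumerate}

In phases (i) and (iii) the values of $|\ep|$ add up to $(4d_{n}-d)\log\lambda+2d\log\lambda\leq5d_{n}\log\lambda$. At most two periods are used only partially, and two more are needed for (ii) and (iv). By (\ref{est:capacity}) there are enough periods.

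\paragraph{\textmd{\textit{Regularity at $t=0$}}}

In both intervals $J'$ we have $|p'/p|\leq2\lambda$, and in the second one $|\sin(\nu t)|\geq1/\lambda$. It follows that
\[
|q/p|\leq C\lambda^{1-d},\qquad|e/p|\leq C\lambda^{3-d},
\]
and that one time derivative of these quotients costs at most a factor $C\lambda$. Therefore
\begin{equation}
|\partial_{t}E|\leq C\lambda^{4-d},\qquad|\partial_{x}^{\alpha}E|\leq C_{\alpha}\lambda^{3+|\alpha|-d}.
\label{est:E}
\end{equation}
Moreover $|\partial_{t,x}^{\alpha}u|\leq C_{\alpha}\lambda^{|\alpha|-d}$ in $[\tau_{n},\tau_{n-1}]\times\mathbb{T}^{2}$, and all these constants are independent of $n$. Since $d\geq5$, the derivatives of $u$ up to order two, and the first space derivatives of $a$, tend to $0$ uniformly as $t\to0^{+}$. If $d_{n}\to+\infty$, the same is true for the derivatives of $u$ and the space derivatives of $a$ of every positive order.

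\paragraph{\textmd{\textit{The matrix belongs to the class}}}

In each of the periods $J$ that we used, $a=I$ at the endpoints and
\[
\|\partial_{t}a(t)\|_{L^{\infty}}\leq\frac{1}{4\pi}\,g_{\lambda}(\max J).
\]
In phases (i) and (iii) this follows from the definition of $\ep_{J}$. In phases (ii) and (iv) it follows for large $n$ from (\ref{est:E}), because $g_{\lambda}\geq\min\{\omega(1),\theta(T)\}>0$. Outside these periods $a=I$.

In particular $\|\partial_{t}a(t)\|_{L^{\infty}}\leq\theta(t)$ for every $t>0$. Now let $s<t$. The monotonicity properties of $\omega$ imply that $\lambda\,\omega(1/\lambda)\sigma\leq2\pi\omega(\sigma)$ for $\sigma\leq2\pi/\lambda$. Hence, if $s$ and $t$ lie in the same period, then
\[
\|a(t)-a(s)\|_{L^{\infty}}\leq\frac{1}{2}\,\omega(t-s).
\]
Otherwise, each of $a(s)$ and $a(t)$ either equals $I$ or can be compared with the value $I$ at an endpoint of its own period that lies in $[s,t]$. This gives the bound $\omega(t-s)$. Thus $a\in\PS(\omega,\theta)$. Finally, $\|a-I\|_{L^{\infty}}\leq\omega(2\pi/\lambda_{n})$ in $[\tau_{n},\tau_{n-1}]$. Therefore $a$ is continuous at $t=0$, and $1/2\leq a\leq2$ if $n_{0}$ is large.
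\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniq}, statement~(2)}

We set $\kappa_{0}:=1/(10\Lambda)$, and we consider a nonzero solution $\sigma$ to (\ref{eqn:ODE}) with $\kappa=\kappa_{0}$.

\paragraph{\textmd{\textit{Case where $\theta$ is finite}}}

Since $0\leq\sigma'\leq\kappa_{0}\theta\sigma$, the function $\sigma$ cannot vanish at a positive time. For large $n$ we define $\tau_{n}$ by $\sigma(\tau_{n})=1/\lambda_{n}$, and this sequence decreases to $0$. For $t\geq\tau_{n}$ we have $g(t,\sigma)/\sigma\leq g_{\lambda_{n}}(t)$, and therefore
\[
\frac{1}{2}\log\lambda_{n}=\int_{\tau_{n}}^{\tau_{n-1}}\frac{\sigma'(t)}{\sigma(t)}\,dt\leq\kappa_{0}\int_{\tau_{n}}^{\tau_{n-1}}g_{\lambda_{n}}(t)\,dt.
\]
This is (\ref{hp:descent}) with $d_{n}\equiv5$.

\paragraph{\textmd{\textit{Case where $\theta\equiv+\infty$}}}

Here $\sigma'=\kappa_{0}\omega(\sigma)$, and the existence of a nonzero solution means that (\ref{hp:osgood}) fails. Since $\sigma/\omega(\sigma)$ is nondecreasing, we have
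\[
b_{n}:=\frac{\log\lambda_{n}}{\lambda_{n}\,\omega(1/\lambda_{n})}\leq2\int_{1/\lambda_{n}}^{1/\lambda_{n-1}}\frac{d\sigma}{\omega(\sigma)},
\]
so that $\sum_{n}b_{n}$ converges. We choose a nondecreasing sequence $d_{n}\geq5$ such that $d_{n}\to+\infty$ and $\sum_{n}d_{n}b_{n}$ still converges. Then (\ref{hp:descent}) holds with $\tau_{n}:=\Lambda\sum_{i>n}d_{i}b_{i}$.

In both cases the conclusion follows from Proposition~\ref{prop:descent}.
\hfill$\Box$

\section{Proof of Corollaries}\label{sec:cor}

\paragraph{\textmd{\textit{Proof of Corollary~\ref{cor:abstract}}}}

In statement~(1) we have $\ell(M)=0$. Hence Theorem~\ref{thm:loss} applies with $\delta=0$ and with $\gamma$ arbitrarily close to $1$.

In statement~(2) we have $r(t,\lambda)\leq L_{1}\log(e+\lambda)$, so that the restriction of $M$ to an interval of length $t$ satisfies $\ell\leq L_{1}t$. Existence follows from Theorem~\ref{thm:loss}. As for uniqueness, here $Z$ is a Young integral, and hence a weak solution of order $\beta$ remains such in every subinterval. We fix an exponent $\gamma'\in(\beta,1)$ with its constant $K'$, and we apply statement~(2) of Theorem~\ref{thm:loss} in consecutive intervals whose length $t$ satisfies $\beta+K'L_{1}t<\gamma'$.

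Statement~(3) is Theorem~\ref{thm:uniq} with $\theta\equiv+\infty$. Indeed, for every $\kappa>0$, the problem $\sigma'=\kappa\,\omega(\sigma)$, $\sigma(0)=0$ has only the zero solution if and only if (\ref{hp:osgood}) holds.
\hfill$\Box$

\paragraph{\textmd{\textit{Proof of Corollary~\ref{cor:wave} -- Statements (1) and (2)}}}

Let us write $Z=(Z_{1},Z_{2})$ according to (\ref{eqn:wave-system}). The solution to (\ref{eqn:wave}) is $u:=u(0)+Z_{2}\in C^{0}([0,T];L^{2}(\Omega))$, and the first component of $U$ is $\nabla u$. The operator $B^{*}B$ is block diagonal, and it acts as $-\Delta$ on the second component. Hence $\|u\|_{L^{2}}+\|U\|_{-\beta}$ is equivalent to the norm of $(u,\rho u_{t})$ in $V_{1-\beta}\times V_{-\beta}$. Statement~(1) is now Theorem~\ref{thm:zygmund}. Statement~(2) follows from Corollary~\ref{cor:abstract} with $\alpha:=1-s$, any $\gamma\in(\alpha,1)$, any $k>KL_{1}$, and $T_{*}\leq T$ such that $\alpha+kT_{*}<\gamma$.

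\paragraph{\textmd{\textit{Proof of Corollary~\ref{cor:wave} -- Statement (3)}}}

We localize the argument of Section~\ref{sec:uniqueness} to the balls $\Omega_{t}:=\{|x-x_{0}|<R_{1}-vt\}$, with $R_{1}<R_{0}$. We define $R$ and $E$ by the same formulas, but pointwise in $x$. We set $w(t):=\max_{\tau\leq t}\|W(\tau)\|_{L^{2}(\Omega_{\tau})}$, and we define $I(t)$ accordingly.

In the ball where the data vanish we have $U=(\nabla Z_{2},\dv Z_{1})$. Hence (\ref{eqn:RE}) holds pointwise, with $Z\cdot U=\dv(Z_{2}Z_{1})$. For almost every $R_{1}$ the divergence theorem gives
\[
\int_{\Omega_{t}}E\,dx\leq2wI+\int_{0}^{t}\int_{\partial\Omega_{\tau}}\left(|Z|^{2}-vE\right)dS\,d\tau.
\]
We observe that
\[
E\geq\frac{\mu_{1}}{2}|W|^{2}-\frac{2}{\mu_{1}}|R|^{2},\qquad|Z|^{2}\leq2\mu_{2}^{2}|W|^{2}+2|R|^{2},
\]
so that $|Z|^{2}-vE\leq C|R|^{2}$ by our choice of $v$.

On the top and on the lateral boundary of the cone, $|R|$ is bounded by the function $\int_{0}^{t}|R_{t}(\tau,x)|\mathbf{1}_{\Omega_{\tau}}(x)\,d\tau$, whose norm in $L^{2}(\Omega_{0})$ is at most $I(t)$. The lateral boundary is a graph over $\Omega_{0}\setminus\Omega_{t}$, with $dS\,d\tau=dx/v$. It follows that $\mu_{1}w^{2}\leq4wI+CI^{2}$, and hence $w\leq C_{0}I$, with $C_{0}$ depending only on $\mu_{1}$ and $\mu_{2}$.

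Under (\ref{hp:osgood}), problem (\ref{eqn:ODE}) has only the zero solution for every $\kappa$. We can therefore define $\sigma_{\ep}$ with $\kappa=3C_{0}$, and conclude as in Section~\ref{sec:uniqueness} that $w\equiv0$. Thus $U$, and with it $u$, vanishes in the cone. It remains to let $R_{1}\to R_{0}$.
\hfill$\Box$

\end{document}
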